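\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ex}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cI}{\mathcal I}
\newcommand{\cV}{\mathcal V}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bH}{\mathbf H}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}

\begin{document}
\title{Surface Corrections to the Lifshitz Tails\\ of Random Wireless Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a lattice of interfering wireless links, each of which is erased independently with a fixed probability. The feasibility of power control is governed by the tail of the integrated density of states $\cN$ of a Bernoulli Anderson model. Moustakas, Mertikopoulos and Bambos showed that, to leading order, $-\log\cN$ is the cost of keeping a large ball free of erasures, and they proposed a correction proportional to its surface. We determine the second term of $\log\cN$ in every dimension $d\ge2$, for every erasure probability and every pathloss exponent $\alpha>d+2$. For $\alpha>d+3$ and for nearest neighbor interference, it is a positive constant times the surface area, with a power-saving remainder. For $d+2<\alpha\le d+3$ it is larger, and we compute it explicitly. As consequences, we obtain the second-order term of the feasibility threshold of a finite network, and we prove the surface correction to the Donsker--Varadhan trapping law predicted by Lubensky. For $d<\alpha<d+2$ we obtain the leading term with a power-saving remainder, and at $\alpha=d+2$ we show that it carries a logarithmic factor.
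\end{abstract}

\section{Introduction}

\IEEEPARstart{P}{ower} control fails when a group of transmitters cannot all reach their target signal-to-interference-and-noise ratio (SINR), however much power they spend. In a large random network, this first happens in an unusually crowded region. Moustakas, Mertikopoulos and Bambos \cite{MMB} made this precise for a lattice network with random erasures. Their main theorem \cite[Theorem~3]{MMB} gives the leading term of $\log\cN(\lambda)$ as $\lambda\to0$, where $\cN$ is the integrated density of states (IDS). For $\alpha>d+2$, this term is proportional to the volume of an erasure-free ball of radius $R\asymp\lambda^{-1/2}$. To match their two-dimensional simulations, they added a term $cR^{d-1}$ with a fitted constant $c>0$ \cite[Sec.~V-C]{MMB}.

The same question arises for random walks among traps. The volume term goes back to Lifshitz \cite{Lif} and was established by Donsker and Varadhan \cite{DV}; see \cite{GRM,KP} for later leading-order results on nonlocal operators. A correction of order $R^{d-1}$ was predicted by Lubensky \cite{Lub} on field-theoretic grounds. On the rigorous side, Bolthausen \cite{Bol} gave a lower bound on the logarithm of the survival probability with error $O(R^{d-1})$. The upper bounds provided by Sznitman's enlargement of obstacles \cite{Szn} and by the estimates of Berestycki and Cerf \cite{BC} have error $R^{d-\chi}$ for some small $\chi>0$. The same gap appears for the lowest eigenvalue in a large box \cite[Eq.~(0.4)]{Szn2}. Ding, Fukushima, Sun and Xu \cite{DFSX} proved that the range of the surviving walk has a boundary of size at most $R^{d-1}\log^CR$. To our knowledge, however, even the order of the second term was open, including for the simple random walk.

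In this paper, we determine both its order and its constant. The main idea is to separate a boundary layer from the principal eigenfunction in such a way that the free energy of the layer is a \emph{submodular} function of the erasure-free region. Submodularity then shows that a rough region cannot do better than a smooth one.

\subsection{Summary of results}

Section~\ref{sec:model} describes the model. Section~\ref{sec:stab} states the two-term expansion of the IDS for $\alpha>d+2$ (Theorem~\ref{thm:main}), a refined leading term for all $\alpha>d$ (Theorem~\ref{thm:all}), and the consequences for finite networks. Section~\ref{sec:dyn} treats the survival probability and the power control dynamics. The main text gives the statements and the intuition, and the longer proofs are in the appendices.

\subsection{Notational conventions}

The constants $c,C>0$ depend only on the model and may change from line to line. We write $|A|$ for cardinality or Lebesgue measure, $\|\cdot\|$ for the $\ell^2$ or $L^2$ norm, and $\Omega_d$ for the volume of the unit ball. The first positive zero of the Bessel function $\mathsf J_{d/2-1}$ is $j$. For $A\subset\Z^d$, $\bar A$ is the union of the unit cubes centered in $A$, and $\bar f$ is the corresponding step extension of a lattice function $f$. Fourier integrals are taken with respect to $dq/(2\pi)^d$. Finally, $X\lesssim Y$ and $X=\tO(Y)$ both mean $|X|\le CY\log^CR$.

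\section{Model description}\label{sec:model}

\subsection{Networks without disorder}

The links sit on $\Z^d$ and have unit direct gain. The gain between distinct links $x,y$ is $J(x-y)\ge0$, and $J(0)=0$. The \emph{pathloss model} of \cite{MMB} is
\begin{equation}\label{eq:path}
J(y)=(1+|y|^2/\varsigma^2)^{-\alpha/2}\quad(y\ne0),\qquad \alpha>d,\ \varsigma>0.
\end{equation}
We also consider \emph{short-range} gains. These are invariant under the symmetries of the lattice, positive on nearest neighbors, and satisfy $\sum_yJ(y)|y|^{3+2\kappa}<\infty$ for some $\kappa\in(0,1/4]$. They include nearest neighbor interference and \eqref{eq:path} with $\alpha>d+3$. In all cases, let
\[
\bH_0f(x)=\sum_yJ(y)\big(f(x)-f(x+y)\big),\qquad
\cE(f)=\langle f,\bH_0f\rangle=\tfrac12\sum_{x,y}J(x-y)\big(f(x)-f(y)\big)^2 .
\]
The symbol of $\bH_0$ is $\eps(q)=\sum_yJ(y)(1-\cos q\cdot y)$, which is at least $c|q|^2$ on $[-\pi,\pi]^d$. We put $t_2=\frac1{2d}\sum_yJ(y)|y|^2$. For \eqref{eq:path}, let $\beta=\min\{\alpha-d,2\}$. Comparing the sum with an integral gives, as $q\to0$,
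\begin{equation}\label{eq:symbol}
\eps(q)=\begin{cases}
t_{\rm eff}|q|^\beta\big(1+O(|q|^c)\big)&\text{if }\alpha\ne d+2,\\
\frac12\varsigma^\alpha\Omega_d|q|^2\big(\log(1/|q|)+O(1)\big)&\text{if }\alpha=d+2,
\end{cases}
\end{equation}
where $t_{\rm eff}>0$ is a constant, equal to $t_2$ if $\alpha>d+2$.

\subsection{Erasures and the connection to random walks}

Each link is erased independently with probability $\mathtt e\in(0,1)$. We write $\omega$ for the set of active links and $\nu=-\log(1-\mathtt e)$, so that $\prob(A\subset\omega)=e^{-\nu|A|}$. Let $\bH$ be the restriction of $\bH_0$ to $\ell^2(\omega)$. For a target SINR $\gamma$ and noise level $\sigma^2$, the optimal powers solve $(\bH+z_\gamma)\mathbf p=\sigma^2\mathbf 1$, where $z_\gamma=\gamma^{-1}-\gamma_c^{-1}$ and $\gamma_c^{-1}=\sum_yJ(y)$.

A finite network is a torus $\T$ with $N$ sites and periodized gains. If $\lambda_\T$ is the lowest eigenvalue of $\bH$ on $\T$, power control is infeasible with probability $P_{\rm inst}(\gamma)=\prob(\lambda_\T\le-z_\gamma)$ \cite[Theorem~1]{MMB}. The IDS $\cN(\lambda)$ is the limit, at its continuity points, of the expected number of eigenvalues per site that do not exceed $\lambda$. The random walk with jump rates $J$ avoids all erasures up to time $t$ with probability
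\[
\widetilde\cN_*(t)=\ex\,(1-\mathtt e)^{|\mathcal R_t|},
\]
where $\mathcal R_t$ is the set of sites that it has visited.

For finite $D\subset\Z^d$, let $\lambda(D)$ be the minimum of $\cE(f)/\|f\|^2$ over nonzero $f$ supported in $D$, with $\lambda(\emptyset)=\infty$. With $\Lambda_n=[-n,n]^d\cap\Z^d$, we set
\[
\lambda_n=\lambda(\omega\cap\Lambda_n),\qquad P_n(\lambda)=\prob(\lambda_n\le\lambda),\qquad Z_n(t)=\ex\,e^{-t\lambda_n}.
\]

\section{Stability analysis}\label{sec:stab}

\subsection{Lifshitz tails beyond the volume term}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $0<\mathtt e<1$. Let $J$ be short-range, or given by \eqref{eq:path} with $\alpha>d+2$. Put $R=j\sqrt{t_2/\lambda}$. There is a constant $\tau\in(0,\infty)$ such that, as $\lambda\to0^+$,
\[
\log\cN(\lambda)=-\nu\Omega_dR^d+\mathcal G(R),
\]
where $\mathcal G(R)$ stands, here and below, for a quantity of the form
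\begin{equation}\label{eq:G}
\mathcal G(R)=\begin{cases}
\tau R^{d-1}+O(R^{d-1-c})&\text{if $J$ is short-range, in particular if }\alpha>d+3,\\
(\tau+o(1))\,R^{d-1}\log R&\text{if }\alpha=d+3,\\
(\tau+o(1))\,R^{2d+2-\alpha}&\text{if }d+2<\alpha<d+3.
\end{cases}
\end{equation}
In the first case, $\tau$ is given by \eqref{eq:tau} below. In the second and third cases it equals, respectively,
\begin{equation}\label{eq:tau2}
\frac{\nu d\Omega_dc_\alpha}{\pi t_2}
\qquad\text{and}\qquad
\frac{\nu d\Omega_dc_\alpha}{t_2}\int_0^\infty\frac{r^{\alpha-d+1}\,\mathsf J_{d/2-1}(r)^2}{(r^2-j^2)^2}\,dr,
\end{equation}
where $c_\alpha=\varsigma^\alpha\int_{\R^d}(y_1^2/2-1+\cos y_1)|y|^{-\alpha}dy$.
\end{theorem}

For the full range of pathloss exponents, we have the following refinement of the leading term.

\begin{theorem}\label{thm:all}
Let $d\ge1$ and let $J$ be given by \eqref{eq:path}. Let $\eps_0$ be the lowest Dirichlet eigenvalue of $(-\Delta)^{\beta/2}$ on a ball of unit volume. If $\alpha\ne d+2$, then
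\[
\log\cN(\lambda)=-\nu\,(t_{\rm eff}\eps_0/\lambda)^{d/\beta}\big(1+O(\lambda^c)\big).
\]
If $\alpha=d+2$, the same holds with $t_{\rm eff}=\frac14\varsigma^\alpha\Omega_d\log(1/\lambda)$ and with $o(1)$ in place of $O(\lambda^c)$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:main} confirms the correction proposed in \cite{MMB}, including its sign. It also shows that, among exponents $\alpha>d+2$, this correction is valid exactly when $\alpha>d+3$. At $\alpha=d+2$, the formula of \cite[Theorem~3]{MMB} cannot be used as stated because $t_2=\infty$, and Theorem~\ref{thm:all} replaces it.
\end{remark}

\subsection{The surface constant}

Multiplying $J$ and $\lambda$ by the same factor changes neither $\cN$ nor $R$. In this subsection and in Appendices~\ref{app:cont}--\ref{app:mid}, we therefore normalize $J$ so that $t_2=\nu$.

Take a large integer $W$, and let $L=W^6$ and $Q=\{0,\dots,L-1\}^d$. For finite $A\subset\Z^d$, define
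\[
\cJ_A(f)=\cE(f)+\nu\,\|1_A-f/W\|^2 .
\]
Let $\cJ_A^Q$ be the same expression with all sums restricted to sites of $Q$. For $A\subset Q$, set
\[
E_Q(A,\omega)=\min\{\cJ_A^Q(f):f=0\text{ off }\omega\cup A\},\qquad
\cP(A)=-\log\ex\,e^{-E_Q(A,\omega)} .
\]
Then $0\le E_Q,\cP\le\nu L^d$, and both vanish for $A=\emptyset$ and $A=Q$. For any set function $\mathcal X$ that vanishes on $\emptyset$ and $Q$, let
\[
I(\mathcal X)=L^{-d}\int_{|\theta|=1}\int_\R\mathcal X\big(\{y\in Q:y\cdot\theta>s\}\big)\,ds\,d\theta .
\]
We will show that the constant of Theorem~\ref{thm:main} for short-range gains is
\begin{equation}\label{eq:tau}
\tau=\tau_W+O(W^{-\kappa/2}),\qquad\text{where}\quad\tau_W=\nu d\Omega_dW-I(\cP).
\end{equation}
Each $\tau_W$ involves only a finite cube, so \eqref{eq:tau} expresses $\tau$ as a limit of finite computations.

The intuition is as follows. Scale the principal eigenfunction $\phi$ to have slope one at the edge of the erasure-free region $A$. Then $f=W(1-e^{-\phi/W})$ retains only a boundary layer of width $W$. The remainder $\phi-f$ vanishes to second order at the edge, so it hardly feels the lattice or the erasures, and it obeys a continuum Faber--Krahn inequality. The layer costs $\cJ_A(f)$, which would be $\nu W$ per unit area against a perfect wall in the continuum. The constant $\tau$ measures how much cheaper a wall of random erasures is.

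\subsection{Instability in finite networks}

The following standard comparison reduces all our questions to boxes.

\begin{lemma}\label{lem:box}
There are $\delta_n\le Cn^{-c}$ such that, for tori of side at least $4n$,
\begin{gather}
(4n)^{-d}P_n(\lambda-\delta_n)\le\cN(\lambda)\le(3n)^dP_n(\lambda+\delta_n),\label{eq:box1}\\
1-\exp\big(-cNn^{-d}P_n(\lambda-\delta_n)\big)\le\prob(\lambda_\T\le\lambda)\le NP_n(\lambda+\delta_n),\label{eq:box2}\\
(3n)^{-d}Z_n(t)\le\widetilde\cN_*(t)\le(4n)^de^{t\delta_n}Z_n(t).\label{eq:box3}
\end{gather}
\end{lemma}

\begin{IEEEproof}
Take $\delta_n=C\sum_yJ(y)\min\{1,|y|/n\}$ with $C$ large. Extend a function $f$ on $\T$ periodically, and let $f_z=f1_{z+\Lambda_n}$. Expanding the quadratic form gives
\[
\sum_{z\in\T}\|f_z\|^2=|\Lambda_n|\,\|f\|^2,\qquad
\sum_{z\in\T}\cE(f_z)\le|\Lambda_n|\big(\cE_\T(f)+\tfrac12\delta_n\|f\|^2\big).
\]
Suppose that $f$ is supported in $\omega$ and vanishes on every box with $\lambda(\omega\cap(z+\Lambda_n))\le\lambda+\delta_n$. Then its Rayleigh quotient exceeds $\lambda+\delta_n/2$. The min-max principle gives the upper bounds in \eqref{eq:box1} and \eqref{eq:box2}.

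For the lower bounds, use independent boxes whose centers are spaced $4n$ apart. Their mutual interaction has norm at most $\delta_n/2$. The principal eigenfunctions of the boxes with eigenvalue at most $\lambda-\delta_n$ therefore span a space on which the quotient is at most $\lambda-\delta_n/2$.

Projecting the walk to the torus of side $4n$ can only reduce its range. Hence $\widetilde\cN_*(t)\le\ex e^{-t\lambda_\T}$, and \eqref{eq:box2} gives the upper bound in \eqref{eq:box3}. For the lower bound, the probabilities of staying in $\omega\cap\Lambda_n$, summed over all starting points, add up to at least $e^{-t\lambda_n}$.
\end{IEEEproof}

The core of the paper is the next estimate, proved in Appendices~\ref{app:cont}--\ref{app:mid}.

\begin{proposition}\label{prop:box}
Under the assumptions of Theorem~\ref{thm:main}, fix $M\ge2$ and put
\begin{equation}\label{eq:tR}
\mu_R=\frac{t_2j^2}{R^2},\qquad t=\frac{\nu d\Omega_d}{2t_2j^2}R^{d+2}.
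\end{equation}
As $R\to\infty$, uniformly for $4R\le n\le t^M$,
\[
\log P_n(\mu_R)=-\nu\Omega_dR^d+\mathcal G(R),\qquad
\log Z_n(t)=-\tfrac{d+2}2\nu\Omega_dR^d+\mathcal G(R).
\]
\end{proposition}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
Use \eqref{eq:box1} with $n$ a power of $R$ so large that $t\delta_n\le1$. Moving $\lambda$ by $\delta_n$ then changes $\nu\Omega_dR^d$ by $O(1)$, and the prefactors contribute $O(\log R)$.
\end{IEEEproof}

\begin{corollary}
Let $d\ge2$ and let $J$ be short-range. If $\lambda=-z_\gamma>0$ is small, $R=j\sqrt{t_2/\lambda}$ and $N\ge\lambda^{-C}$, then
\[
\log P_{\rm inst}(\gamma)=\min\{0,\ \log N-\nu\Omega_dR^d+\tau R^{d-1}\}+O(R^{d-1-c}).
\]
Moreover, let $\gamma_N$ be the supremum of the feasible targets, and let $\nu\Omega_dR_N^d=\log N$. With probability tending to one,
\[
\gamma_c^{-1}-\gamma_N^{-1}=\lambda_\T=t_2j^2\Big(R_N+\frac{\tau}{\nu d\Omega_d}+O(R_N^{-c})\Big)^{-2}.
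\]
\end{corollary}

\begin{IEEEproof}
Insert Proposition~\ref{prop:box} in \eqref{eq:box2}, with $n$ as above. The first claim follows from $1-e^{-x}\ge\frac12\min\{1,x\}$. For the second, take $R=R_N+\tau/(\nu d\Omega_d)\pm R_N^{-c/2}$, with $c<1$ as in \eqref{eq:G}. For the upper sign $NP_n\to0$, and for the lower sign $Nn^{-d}P_n\to\infty$.
\end{IEEEproof}

\section{Long-term behavior of the power control dynamics}\label{sec:dyn}

For $\gamma<\gamma_c$, the deviation from the optimal powers under the Foschini--Miljanic dynamics evolves by $e^{-t(\bH+z_\gamma)}$ \cite[Sec.~VII]{MMB}. If the initial deviation lies between two positive constants, its mean at time $t$ is thus comparable to $e^{-z_\gamma t}\widetilde\cN_*(t)$. Proposition~\ref{prop:box} and \eqref{eq:box3} give the following expansion.

\begin{corollary}\label{cor:DV}
Under the assumptions of Theorem~\ref{thm:main}, with $R$ and $t$ related by \eqref{eq:tR},
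\[
\log\ex\,(1-\mathtt e)^{|\mathcal R_t|}=-\tfrac{d+2}2\nu\Omega_dR^d+\mathcal G(R).
\]
\end{corollary}

\begin{remark}
For short-range gains, the second term is a positive multiple of $t^{(d-1)/(d+2)}$, which is the order predicted in \cite{Lub}. The expansion also holds for $t$ steps of the discrete-time simple random walk, with $J=1/(2d)$ on nearest neighbors. Indeed, the proof of \eqref{eq:box3} applies with $(1-\lambda)^t$ in place of $e^{-t\lambda}$, and $t\mu_R^2=O(R^{d-2})$.
\end{remark}

\section{Conclusions}

We have found the second term of the Lifshitz tail for $d\ge2$ throughout the diffusive range $\alpha>d+2$. For $\alpha>d+3$ it is the free energy of the boundary of the erasure-free ball. For smaller $\alpha$ it comes from long-range interference. We have not determined the second term for $\alpha\le d+2$ or for $d=1$, where we prove only Theorem~\ref{thm:all}. Nor do we know a closed form for the constant \eqref{eq:tau}.

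\appendices

\section{Derivation of the volume term}\label{app:vol}

We use the following known results in the appendices.
\begin{enumerate}
\item[(F1)] \emph{Rearrangement} \cite{LL}. For $w\ge0$, symmetric decreasing rearrangement does not increase $\int|\nabla w|^2$, nor $\iint k(x-y)(w(x)-w(y))^2$ if $k\ge0$ is radial and nonincreasing. This gives the Faber--Krahn inequality $\int|q|^\beta|\hat w|^2\ge\eps_0|\{w>0\}|^{-\beta/d}\|w\|^2$.
\item[(F2)] \emph{Stability} \cite{BDV}. If the lowest Dirichlet eigenvalue of $-\Delta$ on a bounded open set $G$ is at most $1+\eta$ times that of a ball of equal volume, then $|G\triangle B|\le C\sqrt\eta\,|G|$ for one such ball $B$.
\item[(F3)] \emph{Four functions theorem} \cite{AD}. If nonnegative functions on the subsets of a finite set satisfy $a_1(\omega)a_2(\omega')\le a_3(\omega\cup\omega')a_4(\omega\cap\omega')$ for all $\omega,\omega'$, then $\sum a_1\sum a_2\le\sum a_3\sum a_4$.
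\item[(F4)] \emph{Lov\'asz extension} \cite{Lov}. If $\cP$ is submodular on the subsets of $Q$ and $\cP(\emptyset)=\cP(Q)=0$, then $\hat\cP(\varphi)=\int_\R\cP(\{\varphi>s\})\,ds$ is convex and positively homogeneous on $\R^Q$.
\item[(F5)] \emph{Lattice points} \cite{Lan}. For $d\ge2$, a ball of radius $r$ contains $\Omega_dr^d+O(1+r^{d-4/3})$ lattice points, uniformly in its center.
\end{enumerate}
We also use a \emph{sampling principle}: if $u$ is continuous with compact support, some translate of $u$, restricted to $\Z^d$, has Rayleigh quotient at most $\int_{\R^d}\eps|\hat u|^2/\int u^2$. This follows by averaging numerator and denominator over the translates.

\subsection{An isoperimetric bound for the active set}

Let $D=\omega\cap\Lambda_n$ and $b=C\log n$, with $C$ large. Partition $\Z^d$ into cubic \emph{blocks} of side $\ell$. For a union $A$ of blocks, let $\partial A$ be the set of pairs of adjacent blocks of which exactly one lies in $A$. Define
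\[
X_\ell=\max\{|A|-b|\partial A|:A\subset D\text{ is a union of blocks}\}\ge0 .
\]
The second part of the next lemma is a form of Cheeger's argument.

\begin{lemma}\label{lem:cheeger}
We have $\ex e^{\nu X_\ell}\le3$. Further, let $0\le w\le h$ be supported in $D$, and let $\underline w$ equal $w_B=\min_Bw$ on each block $B$. If $|\{\underline w=h\}|\ge X_\ell$, then
\[
Y:=\|\underline w\|^2-X_\ell h^2\le C(b\ell+b^2\ell^{1-d})\,\cE(w).
\]
\end{lemma}

\begin{IEEEproof}
Since $\partial A$ determines $A$, we have $\ex e^{\nu X_\ell}\le\sum_Ae^{-\nu b|\partial A|}\le(1+e^{-\nu b})^{2d|\Lambda_n|}\le3$.

Next, integrate $|A|\le X_\ell+b|\partial A|$ over $A=\{\underline w^2>s\}$, $0<s<h^2$. This gives $Y\le b\sum|w_B^2-w_{B'}^2|$, where the sum is over adjacent blocks. Write
\[
|w_B^2-w_{B'}^2|=(w_B-w_{B'})^2+2|w_B-w_{B'}|\min\{w_B,w_{B'}\}.
\]
In a nonzero term the minimum is less than $h$, and the hypothesis gives $\ell^d\sum_{w_B<h}w_B^2\le Y$. Thus $Y\le b\mathcal D+Cb(\mathcal DY/\ell^d)^{1/2}$, where $\mathcal D=\sum(w_B-w_{B'})^2$. Joining the minimum points of adjacent blocks by paths of length at most $C\ell$ shows that $\mathcal D\le C\ell\cE(w)$. The claim follows.
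\end{IEEEproof}

\begin{lemma}\label{lem:trunc}
Suppose that $\lambda_n\le c/b^2$, and let $\phi\ge0$ be a principal eigenfunction of $D$. For an integer $v>X_1$, let $T$ consist of $v$ sites carrying the largest values of $\phi$, and let $h=\min_T\phi$. Then
\[
(v-X_1)h^2+\sum_{T^c}\phi^2\le Cb^2\lambda_nh\sqrt v\,\|\phi\| .
\]
\end{lemma}

\begin{IEEEproof}
For any $a\ge0$, the eigenvalue equation gives
\begin{equation}\label{eq:flux}
\cE(\phi\wedge a)\le\langle\phi\wedge a,\bH_0\phi\rangle\le\lambda_n\Big(a\sqrt v\,\|\phi\|+\sum_{T^c}\phi^2\Big).
\end{equation}
Apply Lemma~\ref{lem:cheeger} with $\ell=1$ and $w=\phi\wedge h$. Then $Y$ is the left side of the claim, and the last term of \eqref{eq:flux} can be absorbed in it.
\end{IEEEproof}

\subsection{Proof of Theorem~\ref{thm:all}}

Let $V=(t_{\rm eff}\eps_0/\lambda)^{d/\beta}$. By \eqref{eq:box1}, it suffices to estimate $P_n(\lambda)$ when $n$ is a large fixed power of $1/\lambda$. Assume first that $\alpha\ne d+2$.

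Suppose that $\lambda_n\le\lambda$. Apply Lemma~\ref{lem:trunc} with $\|\phi\|=1$, $\eta=b\sqrt\lambda$ and $v=\lfloor(1+\eta)X_1\rfloor+1$. Since $v-X_1\ge\eta v/2$, we get $h\sqrt v\le C\eta$, and then $\|\phi\wedge h\|\le C\eta$. Normalizing $(\phi-h)_+$ gives a unit vector $\psi\ge0$, supported on at most $v$ sites, with $\cE(\psi)\le(1+C\eta)\lambda$.

Define $u$ on $\R^d$ by $\hat u=\hat\psi1_{|q|\le q_0}$, where $q_0=\lambda^{1/(2\beta)}$. By \eqref{eq:symbol}, $|\hat\psi|^2$ has mass at most $C\sqrt\lambda$ outside this ball. Hence $\|u-\bar\psi\|^2\le\vartheta^3$ with $\vartheta=C\lambda^c$. The function $w=(u-\vartheta/\sqrt v)_+$ then satisfies
\[
|\{w>0\}|\le(1+\vartheta)v,\qquad
\|w\|\ge\langle w,\bar\psi\rangle\ge1-2\vartheta,\qquad
t_{\rm eff}\int|q|^\beta|\hat w|^2\le(1+C\lambda^c)\lambda,
\]
the last because truncation does not increase this form. By (F1), $v\ge(1-C\lambda^c)V$, and the same follows for $X_1$. Markov's inequality gives $P_n(\lambda)\le3e^{-\nu(1-C\lambda^c)V}$.

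Conversely, mollify the principal eigenfunction of $(-\Delta)^{\beta/2}$ on a ball of radius $r$ at scale $\sqrt r$. By \eqref{eq:symbol} and the sampling principle, some lattice ball of radius $r+\sqrt r$ has eigenvalue at most $t_{\rm eff}\eps_0(\Omega_dr^d)^{-\beta/d}(1+Cr^{-c})$. Requiring this ball to be active gives the matching lower bound.

For $\alpha=d+2$, take $q_0=\sqrt\lambda$. Then $\eps(q)\ge(1-o(1))t_{\rm eff}|q|^2$ for $|q|\le q_0$, and $\eps(q)\ge c\lambda\log(1/\lambda)$ on the rest of $[-\pi,\pi]^d$. The upper bound follows with $\vartheta=o(1)$. For the lower bound, use $|q|^2\log_+(1/|q|)\le|q|^2\log r+r^{-2}$ and $\log r\sim\frac12\log(1/\lambda)$. \hfill$\blacksquare$

\section{Continuous approximation of the principal eigenfunction}\label{app:cont}

From now on, we work under the assumptions of Proposition~\ref{prop:box} with $t_2=\nu$, and we write $S=R^{d-1}$. Since
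\begin{equation}\label{eq:chern}
P_n(\mu_R)\le e^{t\mu_R}Z_n(t),\qquad t\mu_R=\tfrac d2\nu\Omega_dR^d,
\end{equation}
it suffices to bound $P_n(\mu_R)$ from below and $Z_n(t)$ from above. Both increase with $n$.

\subsection{The continuum ball}

Let $U\ge0$ be the principal Dirichlet eigenfunction of the ball $B_R$, with $|\nabla U|=1$ on the boundary and $U=0$ outside. Rellich's identity gives $\int U^2=t$. Let $F(t)=\min_r(t\mu_r+\nu\Omega_dr^d)$. This minimum is attained at $r=R$, is proportional to $t^{d/(d+2)}$, and satisfies
\begin{equation}\label{eq:ident}
F(t)=\tfrac{d+2}2\nu\Omega_dR^d,\qquad F'(t)=\mu_R,\qquad
\mu_R\int U=\nu d\Omega_dS=-t\,\frac{d\mu_R}{dR}.
\end{equation}
By (F1), every $w\ge0$ in $H^1(\R^d)$ satisfies
\begin{equation}\label{eq:FK}
\nu\int|\nabla w|^2+\nu|\{w>0\}|\ge F(\|w\|^2).
\end{equation}
The distribution $(\Delta+j^2/R^2)U$ is the surface measure of the sphere. Taking Fourier transforms, we obtain, for $g\ge0$ with spherical mean $g_\circ$,
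\begin{equation}\label{eq:bessel}
\int g|\hat U|^2=d\Omega_dR^{d+2}\int_0^\infty g_\circ(r/R)\,\frac{r\,\mathsf J_{d/2-1}(r)^2}{(r^2-j^2)^2}\,dr .
\end{equation}
Put $\Gamma_R=\int_{\R^d}(\nu|q|^2-\eps(q))|\hat U|^2$. The integrand is nonnegative and $\eps$ is bounded, so \eqref{eq:bessel} gives $\Gamma_R\ge cS$. The sampling principle and (F5) yield
\begin{equation}\label{eq:ball}
\log P_n(\mu_R-\Gamma_R/t)\ge-\nu\Omega_dR^d-o(S),\qquad\text{hence}\qquad
\log Z_n(t)\ge-F(t)+\Gamma_R-o(S).
\end{equation}

\subsection{Typical configurations}

Since $e^{-Ct}\le Z_n(t)\le1$, there is an $n\in[t^M,2t^M]$ with $Z_{n+1}(t)\le2Z_n(t)$. We use this $n$ in all upper bounds. Let $\prob_t=Z_n^{-1}e^{-t\lambda_n}\prob$, and let $\phi\ge0$ be a principal eigenfunction of $D$ with $\|\phi\|^2=t$. The next proof removes one erasure at a time, in the spirit of the environment switching of \cite{DFSX}.

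\begin{lemma}\label{lem:typ}
Fix a block size $\ell$. With $\prob_t$-probability at least $1/2$, the following hold.
\begin{enumerate}
\item[(a)] $t\lambda_n+\nu\max\{X_1,X_\ell\}\le-\log Z_n+C$.
\item[(b)] There is a set $T$ with $t\lambda_n+\nu|T|\le-\log Z_n+CS\le F(t)+CS$, such that $\phi\le C\log^2R$ off $T$ and $\sum_{T^c}\phi^2\lesssim S$.
\item[(c)] $|\phi(x)-\phi(y)|\le K|x-y|$ for all $x,y$, where $K=C\sqrt{\log R}$.
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
Lemma~\ref{lem:cheeger} gives $\ex_te^{t\lambda_n+\nu X_\ell}\le3/Z_n$, so (a) holds with probability at least $3/4$. By \eqref{eq:ball}, it implies $\lambda_n\le CR^{-2}$ and $X_1\le CR^d$. Then (b) is Lemma~\ref{lem:trunc} with $v=\lceil X_1+S\rceil$.

For $x\in\Lambda_{n+1}$, let $g_x=t\lambda(D)-t\lambda(D\cup\{x\})$. Then $\ex_te^{g_x}\le e^\nu Z_{n+1}/Z_n\le2e^\nu$. So $g_x\le C\log R$ for all such $x$, with probability at least $3/4$. If $x\notin D$, the test function $\phi+a1_{\{x\}}$ with the best $a$ gives $g_x\ge(J*\phi)(x)^2/\sum_yJ(y)$. Hence $\phi\le K_0=C\sqrt{\log R}$ at every site adjacent to $D^c$.

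Let $\varphi=\phi(\cdot+\mathbf e)-\phi$ for a unit lattice vector $\mathbf e$. Where $|\varphi|>K_0$, both sites lie in $D$, so $\bH_0\varphi=\lambda_n\varphi$ there. Thus $\varphi^+=\max\{|\varphi|,K_0\}$ satisfies $\bH_0\varphi^+\le\lambda_n\varphi^+$ everywhere, and so $\varphi^+\le e^{s\lambda_n}e^{-s\bH_0}\varphi^+$ for $s>0$. Take $s=R^2$. The kernel of $e^{-s\bH_0}$ has $\ell^2$ norm at most $CR^{-d/2}$, and $\|\varphi\|^2\le C\cE(\phi)\le CR^d$. Therefore $\varphi^+\le C(K_0+1)$, which is (c).
\end{IEEEproof}

\subsection{Interpolation}

\begin{lemma}\label{lem:interp}
Let $0<\kappa\le1/4$, and suppose that $0\le\tilde\eps(q)\le\min\{\nu|q|^2,\ \eps(q)+C|q|^{3+2\kappa}\}$ on $\R^d$. There is a kernel $k\ge0$ on $\R^d$ with $\sum_{y\in\Z^d}k(x-y)=1$ and $\sum_{y\in\Z^d}k(x-y)|x-y|^{1+\kappa}\le C$ for all $x$, such that $\cI f(x)=\sum_yk(x-y)f(y)$ satisfies
\[
\int\tilde\eps\,|\widehat{\cI f}|^2\le\cE(f),\qquad
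\|\cI f-\bar f\|^2\le C\cE(f),\qquad
\|\cI f\|^2\ge\|f\|^2-C\|f\|^{1-\kappa}\cE(f)^{(1+\kappa)/2}.
\]
\end{lemma}

\begin{IEEEproof}
Let $k_0$ be the probability on $\Z^d$ proportional to $(1+|y|)^{-d-1-2\kappa}$. Then $|\hat k_0|\le1-c|q|^{1+2\kappa}$ on $[-\pi,\pi]^d$. Let $k_1(x)=\prod_i(1-|x_i|)_+$ and $k=k_1*k_0^{*m}$. The first integral is a quadratic form in $f$ with multiplier
\[
|\hat k_0(q)|^{2m}\sum_{p\in2\pi\Z^d}\tilde\eps(q+p)|\hat k_1(q+p)|^2
\le|\hat k_0(q)|^{2m}\big(\tilde\eps(q)+C|q|^4\big)
\le|\hat k_0(q)|^{2m}\big(1+C|q|^{1+2\kappa}\big)\eps(q).
\]
This is at most $\eps(q)$ for a large fixed $m$. The second bound follows from Minkowski's inequality, because $k$ has a first moment. The multiplier of $\|\cI f\|^2$ is at least $1-C|q|^{1+\kappa}$, so H\"older's inequality gives the third bound.
\end{IEEEproof}

On the event of Lemma~\ref{lem:typ}, the function $u_0=\cI\phi$ satisfies $|u_0-\bar\phi|\le C_1K$ for a constant $C_1$. For $a\ge0$, the truncation $w_a=(u_0-a-C_1K)_+$ therefore obeys
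\begin{equation}\label{eq:wa}
\{\bar\phi>a+2C_1K\}\subset\{w_a>0\}\subset\{\bar\phi>a\},\qquad
t\big(1-C(a+K)/R\big)\le\|w_a\|^2\le t .
\end{equation}
For the lower bound we used $(\phi-a')_+^2\ge\phi^2-2a'\phi$ on $T$, with $a'=a+2C_1K$, and $\sum_T\phi\le\sqrt{|T|t}\le Ct/R$.

\section{Derivation of the surface term}\label{app:surf}

Here $J$ is short-range, so Lemma~\ref{lem:interp} applies with $\tilde\eps=\nu|q|^2$. We take $W^{m_0}\le R\le W^{3m_0}$. The constant $m_0$ is so large that each error $W^CR^{-c}$ below is $o(1/W)$. The proof has four steps.
\begin{enumerate}
\item We show that the boundary layer of any nearly spherical set costs at least $SI(\cP)$, up to a small error.
\item We separate this layer from $\phi$ and obtain an upper bound for $Z_n$.
\item We assemble a test function from the minimizers in the cubes and obtain a lower bound for $P_n$.
\item We compare different values of $W$ to show that $\tau_W$ converges.
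\end{enumerate}

\subsection{The cost of a boundary layer}

For finite $A$, let $E(A,\omega)$ be the infimum of $\cJ_A(f)$ over finitely supported $f$ that vanish off $\omega\cup A$. It is independent of $\omega\cap A$. The use of (F4) to identify a surface energy follows Chambolle, Giacomini and Lussardi \cite{CGL}.

\begin{lemma}\label{lem:layer}
If $|\bar A\triangle B|\le R^{d-2/5}$ for some ball $B$ of radius $R$, then $-\log\ex e^{-E(A,\omega)}\ge S(I(\cP)-1/W)$.
\end{lemma}

\begin{IEEEproof}
We first show that $\cP$ is submodular. The inequality
\[
(a\vee a'-b\vee b')^2+(a\wedge a'-b\wedge b')^2\le(a-b)^2+(a'-b')^2
\]
gives $\cJ^Q_{A\cup A'}(f\vee f')+\cJ^Q_{A\cap A'}(f\wedge f')\le\cJ_A^Q(f)+\cJ_{A'}^Q(f')$. Minimizers take values in $[0,W]$. For $\omega\subset Q$, put $a_A(\omega)=1_{A\subset\omega}\prob(\omega)e^{-E_Q(A,\omega)}$. It follows that
\[
a_A(\omega)\,a_{A'}(\omega')\le a_{A\cup A'}(\omega\cup\omega')\,a_{A\cap A'}(\omega\cap\omega').
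\]
Since $\sum_\omega a_A(\omega)=e^{-\nu|A|-\cP(A)}$, (F3) gives $\cP(A\cup A')+\cP(A\cap A')\le\cP(A)+\cP(A')$. By (F4), $\hat\cP$ is sublinear. Also $0\le\hat\cP(\varphi)\le\nu L^d\operatorname{osc}\varphi$, so
\begin{equation}\label{eq:lip}
|\hat\cP(\varphi)-\hat\cP(\varphi')|\le\nu L^d\operatorname{osc}(\varphi-\varphi').
\end{equation}

Now tile $\Z^d$ by translates of $Q$, and drop all interactions between different cubes. This bounds $E(A,\omega)$ below by a sum of independent terms. Averaging the resulting bound over the $L^d$ tilings gives
\[
-\log\ex e^{-E(A,\omega)}\ge\mathcal S(1_{\bar A}),\qquad\text{where}\quad
\mathcal S(\varrho)=L^{-d}\int_{\R^d}\hat\cP\big(\varrho(x+\cdot)|_Q\big)\,dx .
\]
Let $\varrho$ and $\varrho_0$ be the convolutions of $1_{\bar A}$ and $1_B$ with a smooth radial mollifier of radius $R^{4/5}$. As $\mathcal S$ is convex and translation invariant, $\mathcal S(1_{\bar A})\ge\mathcal S(\varrho)$. By \eqref{eq:lip},
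\[
|\mathcal S(\varrho)-\mathcal S(\varrho_0)|\le W^C\|\nabla(\varrho-\varrho_0)\|_1\le W^CSR^{-1/5}.
\]
Likewise, replacing $\varrho_0(x+y)$ by $\varrho_0(x)+y\cdot\nabla\varrho_0(x)$ changes $\mathcal S(\varrho_0)$ by at most $W^C\|\nabla^2\varrho_0\|_1\le W^CSR^{-4/5}$. In polar coordinates, what remains is $I(\cP)\int|\varrho_0'(r)|r^{d-1}dr\ge I(\cP)(R-R^{4/5})^{d-1}$.
\end{IEEEproof}

\subsection{An upper bound for $Z_n$}

We work on the event of Lemma~\ref{lem:typ}.

\begin{lemma}\label{lem:shape}
The following hold.
\begin{enumerate}
\item[(a)] For $a\ge1$, we have $|T\cap\{\phi\le a\}|\lesssim aS$ and $\sum_{\phi\le a}\phi^2\lesssim a^3S$.
\item[(b)] $|\bar T\triangle B|\lesssim R^{d-1/2}$ for some ball $B$ of radius $R$.
\item[(c)] For $s\ge0$, we have $F(\|(u_0-s)_+\|^2)\ge F(t)-2s\nu d\Omega_dS-\tO\big((1+s)^2SR^{-\kappa}\big)$.
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
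By \eqref{eq:FK} and \eqref{eq:wa}, $t\lambda_n+\nu|\{\phi>a\}|\ge F(t)-C(a+K)S$. For $a\ge C\log^2R$ the set $\{\phi>a\}$ lies in $T$, so Lemma~\ref{lem:typ}(b) gives (a). Smaller $a$ follow by monotonicity.

Let $w=w_a$ with $a=C\log^2R$. Write $|\{w>0\}|=\Omega_dr^d$ and $\mu=\nu\|\nabla w\|^2/\|w\|^2\ge\mu_r$. By \eqref{eq:wa} and Lemma~\ref{lem:typ}(b), $t\mu+\nu\Omega_dr^d\le F(t)+\tO(S)$. The minimum defining $F(t)$ is nondegenerate, so
\[
|r-R|\lesssim R^{1/2},\qquad\mu\le\mu_r\big(1+\tO(1/R)\big).
\]
Now (F2) applies to $\{w>0\}$, which differs from $\bar T$ in measure $\tO(S)$ by (a). This proves (b).

The rearrangement of $w$ also has quotient at most $\mu$. By the spectral gap of $B_r$, its component orthogonal to the principal eigenfunction has relative norm $\tO(R^{-1/2})$. Hence $\int_{w>0}u_0=\int w+\tO(R^d)=\int U+\tO(R^{d+1/2})$. Lemma~\ref{lem:interp} and (a) give $\|u_0\|^2\ge t-CR^{d+1-\kappa}$ and $\int_{w=0}u_0^2\lesssim R^d$. Therefore
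\[
\|(u_0-s)_+\|^2\ge\int_{w>0}(u_0^2-2su_0)\ge t-2s\int U-\tO\big((1+s)R^{d+1-\kappa}\big).
\]
Part (c) follows from \eqref{eq:ident} and the bound $F((t-x)_+)\ge F(t)-\mu_Rx-CR^d(x/t)^2$ for $x\ge0$.
\end{IEEEproof}

We now split $\phi$. Let
\[
\Psi(s)=W(1-e^{-s/W}),\qquad\Theta(s)=1-e^{-2s/W},\qquad\Phi(s)=\int_0^s\sqrt\Theta,
\]
and put $f=\Psi(\phi)$ and $\psi=\Phi(\phi)$. The curve $(\Psi,\Phi)$ has unit speed, so
\begin{equation}\label{eq:split}
\cE(f)+\cE(\psi)\le\cE(\phi)=t\lambda_n .
\end{equation}

\begin{lemma}\label{lem:bulk}
$\cE(\psi)+\nu\sum_{\psi>1}\Theta(\phi)\ge F(t)-\nu d\Omega_dWS-\tO(SW^{-\kappa})$.
\end{lemma}

\begin{IEEEproof}
Let $\cV=\Theta\circ\Phi^{-1}$, so that $\cV'=2(1-\cV)/(W\sqrt{\cV})$. Since $\Phi(s)\asymp s\sqrt{\Theta(s)}$, we have
\[
\cV(a)\asymp\min\{1,a/W\}^{2/3},\qquad\Phi^{-1}(a)\asymp a/\sqrt{\cV(a)},\qquad a\cV'(a)+a^2|\cV''(a)|\le C\cV(a).
\]
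Consequently, for $a\ge2$ and $a'\ge0$,
\[
\cV(a)+\cV'(a)(a'-a)\le\cV(a')1_{a'>1}+C\cV(a)\,|a'/a-1|^{1+\kappa}.
\]
This is Taylor's formula if $|a'/a-1|<1/2$. Otherwise the last term alone dominates the left side.

Let $\tilde\psi=\cI\psi$ and $a_0=2C_1K+2$. Take $a=\tilde\psi(x)$ and $a'=\psi(y)$, and average with the weights $k(x-y)$. The linear term vanishes. Since $\psi$ is $K$-Lipschitz, on $\{\tilde\psi>a_0\}$ we obtain
\begin{equation}\label{eq:jensen}
\cV(\tilde\psi)\le\cI\big(\Theta(\phi)1_{\psi>1}\big)+CK^2\cV(\tilde\psi)\,\tilde\psi^{-1-\kappa}.
\end{equation}
For $a\ge a_0$, the set $\{a<\tilde\psi\le2a\}$ lies in $\{1<\bar\psi\le3a\}\subset\bar T$. By Lemma~\ref{lem:shape}(a), its measure is $\lesssim aS/\sqrt{\cV(a)}$. Summing over dyadic $a$, the last term of \eqref{eq:jensen} has integral $\lesssim S\sum_a\sqrt{\cV(a)}\,a^{-\kappa}\lesssim SW^{-\kappa}$.

Put $u=\Phi^{-1}(\tilde\psi)$ and $h_1=\Phi^{-1}(a_0)\lesssim W^{1/3}$. Since $\Phi$ is convex, $u\ge u_0$. By \eqref{eq:jensen} and Lemma~\ref{lem:interp}, up to an error $\tO(SW^{-\kappa})$ the left side of the lemma is at least
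\begin{align*}
\nu\int_{u>h_1}\Theta(u)\big(|\nabla u|^2+1\big)
&=\int_0^\infty\Theta'(s)\;\nu\int_{u>s\vee h_1}\big(|\nabla u|^2+1\big)\,dx\,ds\\
&\ge\int_0^\infty\Theta'(s)\,F\big(\|(u_0-s\vee h_1)_+\|^2\big)\,ds,
\end{align*}
where we used \eqref{eq:FK}. Under the probability density $\Theta'$, the variable $s\vee h_1$ has mean at most $W/2+h_1^2/W$ and second moment $O(W^2)$. Lemma~\ref{lem:shape}(c) completes the proof.
\end{IEEEproof}

Let $h=\Phi^{-1}(1)\asymp W^{1/3}$. Let $A$ be the union of the blocks of side $\ell=\lfloor h/(2\sqrt dK)\rfloor$ that meet $\{\phi>h\}$. Then $\phi>h/2$ on $A$, so $A\subset D\cap T$. On a block of $A$ adjacent to a block outside $A$, we have $\phi\le2h$. Lemma~\ref{lem:shape}(a) and $d\ge2$ therefore give $|\partial A|\lesssim hS/\ell^d\lesssim SW^{-1/3}$. By Lemma~\ref{lem:shape}(a,b), $A$ also satisfies the hypothesis of Lemma~\ref{lem:layer}. The unions of blocks in $\Lambda_n$ with these two properties form a deterministic family $\mathcal A$ with $\log|\mathcal A|\lesssim SW^{-1/3}$.

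Since $(1-f/W)^2=1-\Theta(\phi)$, we have
\[
\cJ_A(f)=\cE(f)+\nu|A|-\nu\sum_A\Theta(\phi)+\nu W^{-2}\sum_{A^c}f^2 .
\]
The last term is $\lesssim W^{-2}h^3S\lesssim S/W$. Combining this with \eqref{eq:split} and Lemma~\ref{lem:bulk} gives
\[
t\lambda_n+\nu|A|\ge E(A,\omega)+F(t)-\nu d\Omega_dWS-\tO(SW^{-\kappa}).
\]
This holds on an event that carries half of $Z_n$. Hence
\[
Z_n(t)\le2e^{-F(t)+\nu d\Omega_dWS+\tO(SW^{-\kappa})}\sum_{A\in\mathcal A}e^{\nu|A|}\,\prob(A\subset\omega)\,\ex e^{-E(A,\omega)} .
\]
Lemma~\ref{lem:layer} now yields
\begin{equation}\label{eq:upper}
\log Z_n(t)\le-F(t)+S\big(\tau_W+CW^{-\kappa/2}\big).
\end{equation}

\subsection{A lower bound for $P_n$}

Tile $\Z^d$ by the cubes $Q+x$, $x\in L\Z^d$. Let $B$ be the open ball of radius $R$ centered at $z\in[0,L)^d$, and now put $A=B\cap\Z^d$.

\begin{lemma}\label{lem:equi}
Let $\mathcal X$ be a set function on $Q$ that vanishes on $\emptyset$ and $Q$, with $|\mathcal X|\le W^C$. Let $N_{\mathcal X}(z)=\sum_{x\in L\Z^d}\mathcal X((A-x)\cap Q)$. Then the mean of $|N_{\mathcal X}(z)-SI(\mathcal X)|$ over $z$ is at most $W^CR^{-c}S$.
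\end{lemma}

\begin{IEEEproof}
We have $N_{\mathcal X}(z)=\sum_x\Xi(x-z)$, where $\Xi(x)=\mathcal X(\{y\in Q:|x+y|<R\})$. For $x=(R+s)\theta$ with $|\theta|=1$, let $\Xi_0(x)=\mathcal X(\{y\in Q:y\cdot\theta<-s\})$. Both functions vanish unless $|s|\le CL$. They agree unless $|s+y\cdot\theta|\le CL^2/R$ for some $y\in Q$. Thus $\|\Xi-\Xi_0\|_1\le W^CS/R$, and $N_{\mathcal X}$ has mean $SI(\mathcal X)+O(W^CS/R)$.

Fix $s$ and a nonzero $q\in(2\pi/L)\Z^d$. Along each meridian with pole $q/|q|$, the function $\Xi_0$ has at most $2L^d$ jumps. Van der Corput's lemma gives $|\int e^{ia\cos\vartheta}d\vartheta|\le C|a|^{-1/2}$ on every subinterval of $[0,\pi]$. It follows that $|\hat\Xi_0(q)|\le W^CSR^{-1/2}$. The same bound then holds for every nonconstant Fourier coefficient of $N_{\mathcal X}$.

Mollify $N_{\mathcal X}$ at scale $\delta$. The result is within $W^C\delta^{-d}SR^{-1/2}$ of its mean. Since $\Xi$ jumps only across $L^d$ spheres, the mollification changes $N_{\mathcal X}$ by at most $W^C\delta S$ on average. Take $\delta=R^{-1/(2d+2)}$.
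\end{IEEEproof}

Let $\bar E(A')=\ex[E_Q(A',\omega)e^{\cP(A')-E_Q(A',\omega)}]$ be the tilted mean energy of $A'\subset Q$. For $x\in\Z^d$, let $\chi(x)=\min\{1,d_x/W^3\}$, where $d_x$ is the distance from $x$ to the nearest site outside its cube. Call a pair $\{x,y\}$ \emph{bad} if exactly one of its sites is in $A$, unless both lie in the same cube and $\chi(x)=\chi(y)=1$. The total $J$-weight of the bad pairs has mean over $z$ at most
\[
C\sum_yJ(y)\,|y|S\,\frac{W^3+|y|}{L}\le CSW^{-3}.
\]
By Markov's inequality, we may fix $z$ such that this weight is at most $CSW^{-3}$ and $|N_{\mathcal X}(z)-SI(\mathcal X)|\le S/W$ for both $\mathcal X=\cP$ and $\mathcal X=\bar E$.

Let $Y=\sum_{x\in L\Z^d}E_Q((A-x)\cap Q,\omega-x)$. Under the tilted law $e^{N_\cP(z)-Y}\prob$, the terms are independent, and $Y$ has mean $N_{\bar E}(z)$ and variance at most $W^CS$. So $|Y-SI(\bar E)|\le2S/W$ with tilted probability at least $1/2$. Since $Y$ is independent of $\omega\cap A$, (F5) gives
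\begin{equation}\label{eq:prob}
\log\prob\big(A\subset\omega,\ Y\le SI(\bar E)+2S/W\big)\ge-\nu\Omega_dR^d+S\big(I(\bar E)-I(\cP)-C/W\big).
\end{equation}

Center $U$ at $z$, and put
\[
m=e^{-U/W}1_B,\qquad g=\Psi(U)=W(1_B-m),\qquad\zeta=U-g.
\]
Let $\rho$ denote the distance to $\partial B$. In $B$ we have $U\asymp\rho$, $U=\rho(1+O(\rho/R))$ and $|\nabla U|^2=1+O(\rho/R)$. In particular, $Y\le\cJ_A(g)\le CWS$.

\begin{lemma}\label{lem:glue}
There is a function $0\le f\le W$, supported in $(\omega\cup A)\cap B(z,2R)$, with $\cJ_A(f)\le Y+CS/W$.
\end{lemma}

\begin{IEEEproof}
Let $f_0$ equal the minimizer in each cube, and let $\eta=f_0-W1_A$. Then $\nu\|\eta\|^2\le W^2Y$, and $\eta$ vanishes on cubes contained in $A$ or in $A^c$. Take $f=W1_A+\chi\eta$. This does not increase the second term of $\cJ_A$. For a pair that is not bad,
\[
|f(x)-f(y)|\le1_{\text{same cube}}\,|f_0(x)-f_0(y)|+W^{-3}|x-y|\big(|\eta(x)|+|\eta(y)|\big).
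\]
For a bad pair, $|f(x)-f(y)|\le W$. By Cauchy--Schwarz, $\cJ_A(f)\le Y+CW^{-2}Y+CW^2\cdot SW^{-3}$.
\end{IEEEproof}

\begin{lemma}\label{lem:test}
Let $\cQ=\cE-\mu_R\|\cdot\|^2$, and let $f$ be as in Lemma~\ref{lem:glue}. Then $\cQ(f+\zeta)\le Y-\nu d\Omega_dWS+CSW^{-\kappa}$.
\end{lemma}

\begin{IEEEproof}
The function $\zeta$ is $C^{1,1}$ on $\R^d$, and off $\partial B$ it satisfies $|\nabla^i\zeta|\le C(W+\rho)^{1-i}$ for $1\le i\le4$. Treating $|y|\le\rho/2$ and $|y|>\rho/2$ separately, we find
\[
|\zeta(x+y)+\zeta(x-y)-2\zeta(x)-(y\cdot\nabla)^2\zeta(x)|\le\frac{C|y|^2}{W+\rho}\min\{1,|y|/\rho\}^2 .
\]
(On $\partial B$ we set $\nabla^2\zeta=0$.) Hence $|\bH_0\zeta+\nu\Delta\zeta|\le C\varpi$, where $\varpi=(W+\rho)^{-1}(1+\rho)^{-1-\kappa}$. Summing over shells of unit width gives $\langle U,\varpi\rangle\le CSW^{-\kappa}$. A direct calculation shows that
\[
(-\nu\Delta-\mu_R)\zeta=-\frac\nu Wm|\nabla U|^2+\mu_R(g-Um)=-\frac\nu Wm+O(\varpi+WR^{-2}1_B).
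\]
Let $\xi=f-g$, so that $1_A-f/W=m-\xi/W$. Expand $\cQ(f+\zeta)$, and use $\cQ(f)\le\cE(f)=\cJ_A(f)-\nu\|m-\xi/W\|^2$. The terms in $\langle m,\xi\rangle$ cancel, which leaves
\[
\cQ(f+\zeta)\le\cJ_A(f)+\Big[\cQ(\zeta)-\nu\|m\|^2-\frac{2\nu}W\langle g,m\rangle\Big]
+\Big[C\langle|\xi|,\varpi\rangle-\frac\nu{W^2}\|\xi\|^2\Big]+CSW^{-\kappa}.
\]

In the first bracket, replace $\bH_0\zeta$ by $-\nu\Delta\zeta$, at a cost of at most $C\langle U,\varpi\rangle$. We then have the lattice sum of a radial function whose variation along a radius is at most $W^C$. By (F5), it equals the corresponding integral up to $W^CR^{d-4/3}$. Since $U$ is an eigenfunction and $g$ vanishes on $\partial B$,
\[
\int\big(\nu|\nabla\zeta|^2-\mu_R\zeta^2\big)=\int\big(\nu|\nabla g|^2-\mu_Rg^2\big)\le\nu\int m^2|\nabla U|^2 .
\]
Up to these errors, the first bracket is thus at most
\[
\nu\int m^2(|\nabla U|^2-1)-2\nu\int m(1-m)=-\nu d\Omega_dWS+O(W^2S/R).
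\]

For the second bracket, consider a shell $\Sigma$ of unit width centered at $z$. Assign each $x\in\Sigma$ to the lattice line through $x$ in the direction of the largest coordinate of $x-z$ in absolute value. Each line receives at most $C$ sites, and on it $\max\xi^2$ is bounded by the total variation of $\xi^2$. Hence $\sum_\Sigma\xi^2\le C\|\xi\|\cE(\xi)^{1/2}$. Moreover $\cE(\xi)\le CWS$, and the shells that meet the support of $\xi$ have at most $CS$ sites. Therefore
\[
\langle|\xi|,\varpi\rangle\le CS^{3/4}W^{-1/4}(\|\xi\|/W)^{1/2}.
\]
By Young's inequality, the second bracket is at most $CSW^{-1/3}$.
\end{IEEEproof}

If $A\subset\omega$ and $n\ge3R$, then $f+\zeta=U+\xi$ is supported in $\omega\cap\Lambda_n$. Its squared norm is $t(1+O(W/R))$. Put $y_W=I(\bar E)-\nu d\Omega_dW$. This number does not depend on $R$, and $|y_W|\le W^C$. Lemma~\ref{lem:test} and \eqref{eq:prob} give
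\[
\log P_n\Big(\mu_R+\frac St\big(y_W+CW^{-\kappa}\big)\Big)\ge-\nu\Omega_dR^d+S\big(\tau_W+y_W-C/W\big).
\]
Apply this at the radius $R+(y_W+2CW^{-\kappa})/(\nu d\Omega_d)$ in place of $R$. By \eqref{eq:ident}, the argument of $P_n$ is then at most $\mu_R$, and the change in the volume term cancels $Sy_W$. For $2W^{m_0}\le R\le W^{3m_0}/2$ and $n\ge4R$, we obtain
\begin{equation}\label{eq:lower}
\log P_n(\mu_R)\ge-\nu\Omega_dR^d+S\big(\tau_W-CW^{-\kappa}\big).
\end{equation}

\subsection{Convergence of $\tau_W$}

By \eqref{eq:chern}, \eqref{eq:upper} and \eqref{eq:lower}, both
\[
S^{-1}\big(\log P_n(\mu_R)+\nu\Omega_dR^d\big)\qquad\text{and}\qquad S^{-1}\big(\log Z_n(t)+F(t)\big)
\]
lie within $CW^{-\kappa/2}$ of $\tau_W$. Neither depends on $W$. For $W\le W'\le2W$, the radius $R=W^{2m_0}$ is admissible for both widths, so $|\tau_W-\tau_{W'}|\le CW^{-\kappa/2}$. Summing over dyadic scales proves \eqref{eq:tau} with a finite limit $\tau$. Taking $W=\lfloor R^{1/(2m_0)}\rfloor$ proves Proposition~\ref{prop:box} for short-range gains. Finally, $\tau>0$ by \eqref{eq:ball}, since $\Gamma_R\ge cS$. \hfill$\blacksquare$

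\section{Details for pathloss exponents $d+2<\alpha\le d+3$}\label{app:mid}

Write the normalized gains as $J(y)=J_\infty|y|^{-\alpha}(1+O(|y|^{-2}))$, and rescale $c_\alpha$ accordingly. With $\Upsilon(x)=x^2/2-1+\cos x$, we have $\nu|q|^2-\eps(q)=\sum_yJ(y)\Upsilon(q\cdot y)$. Define
\[
\tilde J(y)=J_\infty\max\{|y|,r_0\}^{-\alpha},\qquad
\Delta_0(q)=\int\tilde J(y)\Upsilon(q\cdot y)\,dy,\qquad
\tilde\eps(q)=\nu|q|^2-\Delta_0(q).
\]
Then $0\le\Delta_0\le\eta|q|^2$, where $\eta=\frac1{2d}\int\tilde J|y|^2$ is as small as we wish for a large fixed $r_0$. Also $\tilde\eps=(\nu-\eta)|q|^2+\int\tilde J(y)(1-\cos q\cdot y)\,dy$. Hence the form $\tilde\cE(w)=\int\tilde\eps|\hat w|^2$ does not increase under truncation or, by (F1), under rearrangement.

Fix $\kappa\le1/4$ with $0<2\kappa<\alpha-d-2$. Comparing the sum with the integral shows that both $\nu|q|^2-\eps$ and $\Delta_0$ equal $c_\alpha|q|^{\alpha-d}+O(|q|^{3+2\kappa})$ near zero. So Lemma~\ref{lem:interp} applies to $\tilde\eps$. Now use \eqref{eq:bessel}. For $\alpha<d+3$ we apply dominated convergence, and for $\alpha=d+3$ we use that $r\mathsf J_{d/2-1}(r)^2$ has mean $1/\pi$ at infinity. We find that $\Gamma_R$ has the form \eqref{eq:G} with the constants \eqref{eq:tau2}. Frequencies outside any fixed neighborhood of zero contribute only $O(S)=o(\Gamma_R)$, so
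\begin{equation}\label{eq:small}
\int\Delta_0|\hat U|^2\sim\Gamma_R,\qquad\int\Delta_0^2|q|^{-2}|\hat U|^2=o(\Gamma_R).
\end{equation}

\subsection{A lower bound for $P_n$}

Fix $\delta>0$ and apply \eqref{eq:ball} at the radius $R-(1-\delta)\Gamma_R/(\nu d\Omega_dS)$. By \eqref{eq:ident}, the resulting eigenvalue is at most $\mu_R$ for large $R$. As $\delta$ is arbitrary, $\log P_n(\mu_R)\ge-\nu\Omega_dR^d+(1-o(1))\Gamma_R$.

\subsection{An upper bound for $Z_n$}

Let $\xi\in H_0^1(B_R)$ be orthogonal to $U$. The spectral gap of the ball and \eqref{eq:small} give, for small $\eta$,
\[
\tilde\cE(U+\xi)-\mu_R\|U+\xi\|^2\ge(c-\eta)\|\nabla\xi\|^2-\int\Delta_0|\hat U|^2-2\int\Delta_0|\hat U||\hat\xi|\ge-(1+o(1))\Gamma_R .
\]
Since $\|U+\xi\|^2\ge t$, the lowest eigenvalue of $\tilde\cE$ on $B_R$ is at least
\begin{equation}\label{eq:pert}
\mu_R-(1+o(1))\Gamma_R/t .
\end{equation}

We claim that, on the event of Lemma~\ref{lem:typ}, there is a level $a$ with
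\begin{equation}\label{eq:level}
(a+K)S=o(\Gamma_R),\qquad t\lambda_n+\nu|\{\phi>a\}|\le-\log Z_n+o(\Gamma_R).
\end{equation}
For $\alpha<d+3$, take $a=C\log^2R$ and use Lemma~\ref{lem:typ}(b). For $\alpha=d+3$, take $\ell=\lceil\log^{1/4}R\rceil$, $h=\log^{7/8}R$, $a=2h$ and $w=\phi\wedge h$. Since $K\ell=o(h)$, we have $\{\phi>a\}\subset\{\underline w=h\}$. By \eqref{eq:flux}, $\cE(w)\le ChS$. Lemma~\ref{lem:cheeger} then gives
\[
|\{\phi>a\}|\le X_\ell+C(b\ell+b^2/\ell)S/h\le X_\ell+CS\log^{7/8}R ,
\]
and \eqref{eq:level} follows from Lemma~\ref{lem:typ}(a).

Write $|\{\phi>a\}|=\Omega_dr^d$. The rearrangement of $w_a$ is supported in $B_r$ and has $\tilde\cE$-energy at most $t\lambda_n$. From \eqref{eq:wa}, \eqref{eq:level} and $\tilde\eps\ge c|q|^2$, we get $r\asymp R$. Applying \eqref{eq:pert} at the radius $r$ gives
\[
-\log Z_n(t)\ge t\mu_r+\nu\Omega_dr^d-(R/r)^{d+2}\Gamma_r-o(\Gamma_R).
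\]
The left side is at most $F(t)$ by \eqref{eq:ball}, and $\Gamma_R=o(R^d)$. This forces $r\sim R$. Hence $\log Z_n(t)\le-F(t)+(1+o(1))\Gamma_R$, which completes the proof of Proposition~\ref{prop:box}. \hfill$\blacksquare$

\end{document}
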